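\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\rep}{\mathrm{rep}}
\newcommand{\result}[1]{\medskip\noindent{\bf Theorem:} #1\medskip}

\begin{document}
\title{How Much Interaction Does Economic Efficiency Require?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how the welfare attainable in a combinatorial auction with $m$ items and polynomial communication depends on the number of rounds. For subadditive or XOS bidders and every fixed $r$, the best approximation ratio in $r$ rounds is $\Theta(m^{1/(2r+2)})$. For XOS bidders, a constant ratio becomes possible at $(1\pm o(1))\log m/\log\log m$ rounds. For submodular and for gross substitutes bidders, the best ratio in one round is $\tilde\Theta(m^{1/5})$, which answers a question of Dobzinski, Nisan and Oren. We also show that submodular valuations have $\tilde O(m^{1/3})$-approximate sketches, matching the lower bound of Balcan and Harvey.
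\end{abstract}

\section{Introduction}

To allocate goods well, one has to learn something about preferences that are scattered among many people. Hayek \cite{H45} argued that markets move this information better than planners do. Dobzinski, Nisan and Oren \cite{DNO14} made the argument precise using communication complexity. In their model the bidders speak in rounds, all at once, and a referee then allocates the $m$ items. A planned economy corresponds to a single round. Their main theorem says that one round of sub-exponential communication cannot give an $m^{1/4-\epsilon}$-approximation to the welfare of XOS bidders. With unrestricted interaction, polynomial communication gives a $2$-approximation even for subadditive bidders \cite{F09}.

So interaction is needed, and this paper asks exactly what each round is worth. We consider two settings, whose answers turn out to differ. In this introduction all protocols are randomized and use polynomial communication.

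\subsection{Combinatorial Auctions with Subadditive Bidders}

The protocols of \cite{DNO14} have ratio $\tilde O(m^{1/3})$ in one round and $\tilde O(r\,m^{1/(r+1)})$ in $r$ rounds. Assadi \cite{A17} proved a lower bound with exponent $1/(2r+1)$ for $r$-round protocols that estimate the \emph{value} of the optimum. An allocation yields an estimate after one more round, so this gives the exponent $1/(2r+3)$ for finding an allocation. Thus the right exponent was not known for any $r$. For $r=1$, Assadi suggested that it might be $1/4$. We close the gap from both sides.

\result{For every fixed $r\ge1$, the best approximation ratio of an $r$-round protocol is $\Theta(m^{1/(2r+2)})$, both for subadditive and for XOS bidders.}

\noindent The algorithm maintains, for each item, a list of players who may still receive it. In each round the players quote personal prices, and each item keeps only the highest quotes. Unless a good allocation has already been revealed, the lists can be shortened by the \emph{square} of the approximation ratio at little loss. The same algorithm shows that Assadi's exponent for value estimation is optimal for every $r$. The lower bound nests the hidden center of \cite{DNO14} recursively, as in \cite{A17}, and uses the round elimination method of Alon, Nisan, Raz and Weinstein \cite{ANRW15}.

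For XOS bidders we can also follow the tradeoff as $r$ grows. Assadi showed that a constant ratio requires $\Omega(\log m/\log\log m)$ rounds, while the protocol of \cite{DNO14} reaches only a polylogarithmic ratio.

\result{For XOS bidders and $r\le\log m$, the best ratio in $r$ rounds is between $\Omega\big((m/\log m)^{1/(2r+2)}/\sqrt r\big)$ and $O\big(m^{1/(2r+2)}/\sqrt r+\log r\big)$. For every fixed $0<\eta<1$, a constant ratio is possible in $(1+\eta)\frac{\log m}{\log\log m}$ rounds and impossible in $(1-\eta)\frac{\log m}{\log\log m}$ rounds.}

\noindent This algorithm is a variant of proportional response \cite{WZ07}. As in Braverman, Mao and Weinberg \cite{BMW18}, a player reports a list of clauses that maximizes a concave objective. Round complexities of order $\log/\log\log$ are also known for vertex cover \cite{BCS16} and for matching \cite{BO17,MMS26}.

\subsection{Combinatorial Auctions with Submodular Bidders}

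The first open question of \cite{DNO14} asks for the best one-round ratio for submodular or gross substitutes bidders. With interaction, the gross substitutes case can be solved exactly \cite{NS06}. Dobzinski, Ron and Vondr\'ak \cite{DRV22} proved a one-round lower bound of $m^{1/16}$ for matroid rank functions, which belong to both classes. Qiu \cite{Q26} refined their distribution on the way to an $\tilde\Omega(m^{1/7})$ lower bound for deterministic dominant-strategy mechanisms with gross substitutes bidders. The best upper bound was $\tilde O(m^{1/3})$.

\result{For matroid rank, gross substitutes and submodular bidders, the best one-round ratio is $\tilde\Theta(m^{1/5})$. The best $r$-round ratio is between $\tilde\Omega(m^{1/(4r+1)})$ and $\tilde O(m^{1/(2r+3)})$. A constant ratio takes $\Theta(\log m/\log\log m)$ rounds.}

\noindent The lower bound extends the matroids of Balcan and Harvey \cite{BH18}: we show how to hide many arbitrary matroids inside one slightly larger matroid. The upper bound rests on a new way to summarize a submodular function, which has a further consequence. An \emph{$\alpha$-sketch} of a valuation is a polynomial-length description that determines the value of every bundle to within a factor $\alpha$. For submodular valuations the best $\alpha$ was known to be between $\tilde\Omega(m^{1/3})$ \cite{BH18} and $\tilde O(\sqrt m)$ \cite{GHIM09}; see also \cite{BDFKNR12}.

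\result{Every submodular valuation has an $O(m^{1/3}\log m)$-sketch.}

\paragraph{Open Questions.}
Our two exponents for submodular bidders agree only when $r=1$, and we do not know the right exponent for $r\ge2$. For general subadditive bidders our upper bound carries a factor $r$, so it does not determine how many rounds a constant ratio takes. Finally, all our upper bounds concern communication only. They ignore running time and incentives.

\section{Preliminaries}

\noindent\textbf{Combinatorial Auctions.} There are $n$ players and a set $M$ of $m$ items. Player $i$ has a monotone valuation $v_i$ with $v_i(\emptyset)=0$. Values are integers with $\mathrm{poly}(m)$ bits. $\OPT$ is the largest welfare $\sum_iv_i(A_i)$ of an allocation. For sets $U=(U_1,\dots,U_n)$, $\OPT(U)$ is the largest welfare subject to $A_i\subseteq U_i$. We write $v(j\mid X)=v(X+j)-v(X)$, and $q(S)=\sum_{j\in S}q_j$ for a vector $q$.

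A valuation is \emph{subadditive} if $v(S\cup T)\le v(S)+v(T)$, and \emph{submodular} if $v(j\mid X)$ is nonincreasing in $X$. It is \emph{XOS} if $v(S)=\max_aa(S)$ over a family of nonnegative vectors, called \emph{clauses}. We may take the clauses to be the vertices of $\{a\ge0: a(S)\le v(S)\ \forall S\}$, so they have polynomial length. A \emph{matroid rank function}, or briefly a matroid, is a submodular valuation whose marginal values are $0$ or $1$. The classes are nested: matroid rank, gross substitutes, submodular, XOS, subadditive.

\medskip\noindent\textbf{Protocols.} In each round all players simultaneously write $\ell$ bits each on a public blackboard. A referee then reads the blackboard and outputs an allocation. Public and private coins are allowed. The ratio is $\alpha$ if the expected welfare is at least $\OPT/\alpha$ on every input. All our algorithms have $\ell=\mathrm{poly}(m)$, and all our hard instances have $n\le m$. Our algorithms produce a constant number of \emph{candidate} allocations. The referee outputs a random one, which loses only a constant factor.

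\medskip\noindent\textbf{Rounding.} A \emph{fractional allocation} is a vector $x\ge0$ with $\sum_Sx_{i,S}\le1$ for every player $i$ and $\sum_i\sum_{S\ni j}x_{i,S}\le1$ for every item $j$. Feige \cite{F09} gave a randomized rounding that looks only at $x$ and, for all subadditive valuations, has expected welfare at least $\frac12\sum_{i,S}x_{i,S}v_i(S)$.

\section{A Lower Bound for Subadditive Combinatorial Auctions}

\begin{theorem}\label{thm:xos-lb}
Every $r$-round protocol for XOS bidders with $\ell$-bit messages has ratio $\Omega\big((m/\log(m\ell))^{1/(2r+2)}/\sqrt r\big)$. If $r$ and $c$ are fixed and $\ell\le m^c$, the ratio is $\Omega(m^{1/(2r+2)})$.
\end{theorem}

We first analyze a guessing game that does not mention valuations, and then embed it in an auction. Section~\ref{sec:gs-lb} embeds the same game in a different way.

\subsection{The ``Hidden Owner'' Problem}

Fix integers $k,G,L,P$. An instance of level $s$ has $n_s=kG^s$ players and $n_sP$ \emph{tokens}, and each player owns $P$ tokens.
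\begin{itemize}
\item At level $0$ the tokens form $P$ rows of $k$ tokens. Each row is matched to the $k$ players by an independent random bijection. A player's input is the set of tokens he owns.
\item At level $s\ge1$ there are $G$ groups of players. Each group draws an independent instance of level $s-1$, and these instances supply the tokens and their owners. Let $X_i$ be the input of player $i$ in his group's instance.
\item Independently, a \emph{setup} $Z$ is drawn. It determines a label $\phi_g$ and an index $J_g\in[L]$ for each group $g$. We require only that each $J_g$ be uniform and independent of $\phi_g$.
\item Player $i$ in group $g$ receives $(\phi_g,Y_i^1,\dots,Y_i^L)$. Here $Y_i^{J_g}=X_i$, and the other $Y_i^l$ are fresh independent samples from the distribution of $X_i$.
\end{itemize}
The referee sees the blackboard, the setup $Z$, and recursively all setups of the $G$ instances. He guesses the owner of every token. His \emph{score} is the fraction of correct guesses.

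\begin{lemma}\label{lem:game}
At level $r$, every $r$-round protocol has expected score at most $1/k+r\sqrt{n_r\ell/L}$.
\end{lemma}
\begin{proof}
For $r=0$ this is clear. Let $r\ge1$, and fix the coins so that the protocol is deterministic. Let $\Pi=(\Pi_i)$ be the first-round messages, and let $\Theta$ denote the $G$ instances of level $r-1$. Given $(\Theta,Z)$ the messages are independent, and the law of $\Pi_i$ depends only on $X_i,\phi_g,J_g$, where $g$ is the group of $i$. Also $J_g$ is independent of the input of $i$, and the $Y_i^l$ are independent given $\phi_g$. Hence
\[
I(\Theta;\Pi\mid Z)\le\sum_iI(X_i;\Pi_i\mid\phi_g,J_g)=\sum_i\frac1L\sum_{l=1}^LI(Y_i^l;\Pi_i\mid\phi_g)\le\frac{n_r\ell}L .
\]
Since $\Theta$ is independent of $Z$, Pinsker's inequality shows that the joint law of $\Theta$ and $(Z,\Pi)$ is within total variation distance $\epsilon=\sqrt{n_r\ell/L}$ of the product of their laws.

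Given $(\Theta,Z,\Pi)$ the players' inputs are independent, and the law of the $i$th input depends only on $(X_i,Z,\Pi_i)$. So players who hold only the $X_i$ can proceed as follows. They draw $(Z,\Pi)$ with public coins. Each player completes his input privately from its conditional law, or arbitrarily if that law is undefined. They then run rounds $2,\dots,r$. This changes the expected score by at most $\epsilon$.

Some group scores at least the average, and the instances of the other groups can be drawn with public coins. We obtain an $(r-1)$-round protocol for level $r-1$ whose score is smaller by at most $\epsilon$. The lemma follows by induction.
\end{proof}

\subsection{The Reduction (Hidden Owner $\rightarrow$ XOS Bidders)}

\begin{lemma}\label{lem:xos-red}
Let $k\ge2$, $n=r^rk^{2r+1}$ and $L\ge n\ell r^2k^2$. Suppose that there are words $c^1,\dots,c^L\in[k]^t$, any two of which agree in at most $d$ positions. Then every $r$-round protocol for $n$ XOS bidders and $2nt$ items has ratio at least $(4/k+d/t)^{-1}$.
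\end{lemma}
\begin{proof}
Take $P=t$ and $G=rk^2$, so that $n_r=n$. The items at level $s$ are $[t]\times[G+k-1]^s\times[k]$. We call the first coordinate the \emph{row} and the elements of $[G+k-1]$ \emph{boxes}.

The setup at each level is drawn as follows. For every row $h$, choose distinct boxes $\beta_h(1),\dots,\beta_h(G)$ at random, and call the other $k-1$ boxes \emph{central} for that row. For every group $g$, choose $J_g$ uniformly. For every row $h$, let $\phi_{g,h}$ be a random injection from $[k]$ to the boxes that sends $c^{J_g}_h$ to $\beta_h(g)$ and all other symbols to central boxes. Whatever $J_g$ is, the label $\phi_g=(\phi_{g,h})_h$ consists of independent uniform injections. So this is a legal setup.

Each input defines a family of \emph{bundles}, each with one item in every row. Each token has a \emph{location} among the items. At level $0$ the items are the tokens, and a player's only bundle is the set of tokens he owns. At level $s$, for every $l$ and every bundle $S$ of $Y_i^l$, player $i$ has the bundle
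\[
\{(h,\phi_{g,h}(c_h^l),w):(h,w)\in S\}.
\]
A token of group $g$ that was located at $(h,w)$ is now located at $(h,\beta_h(g),w)$. At level $r$ we let $v_i(A)=\max_S|A\cap S|$ over the bundles of $i$. This valuation is XOS.

Call the token locations \emph{core} items, and let $T_i$ be the locations of the tokens of $i$. Then $T_i$ is a bundle of $i$, and every other bundle of $i$ has at most $d$ core items. For bundles with $l=J_g$ this holds by induction. A bundle with $l\ne J_g$ uses a central box in every row where $c^l$ and $c^{J_g}$ differ, and central boxes contain no core items.

Thus $\OPT\ge nt$. There are $nt$ core items, and the total number of items is
\[
tk(G+k-1)^r\le nt\,e^{1/k}\le nt(1+2/k).
\]
So an allocation $(A_i)$ has welfare at most $2nt/k+nd+\sum_i|A_i\cap T_i|$. A referee who knows the setups can guess that each token belongs to the player who receives its location. By Lemma~\ref{lem:game}, $\E\sum_i|A_i\cap T_i|\le2nt/k$. Hence the expected welfare is at most $nt(4/k+d/t)$.
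\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:xos-lb}]
We may add worthless items, so it suffices that $2nt\le m$. Then $rk\le n\le m$, and $L=m^3\ell$ is large enough.

Let $t=\lceil6k\ln L\rceil$. Two random words agree in more than $d=2t/k$ positions with probability at most $e^{-t/3k}\le L^{-2}$. So suitable words exist, and the ratio is at least $k/6$. Choose the largest $k$ with $14r^rk^{2r+2}\ln L\le m$. This gives the first bound, which is trivial if $k<2$.

For the second bound, let $t=k$ be the largest prime with $2r^rk^{2r+2}\le m$. Take as words the polynomials over $\mathbb F_k$ of degree at most $d$. For a constant $d=d(r,c)$ and large $m$ there are at least $L$ of them. The ratio is at least $k/(4+d)$.
\end{proof}

\section{Algorithms for Subadditive Combinatorial Auctions}

\subsection{An $O(r\,m^{1/(2r+2)})$-Approximation in $r$ Rounds}

\begin{theorem}\label{thm:sa}
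For every $r\le\log m$ there is an $r$-round protocol for subadditive bidders with ratio $O(r\,m^{1/(2r+2)})$.
\end{theorem}

Fix an integer $\alpha\ge1$. Each player has a public set $U_i$ of items that he may still receive. The protocol repeats the following \emph{pruning round}, which has an integer parameter $D\ge1$.

\subsubsection*{The Algorithm (one pruning round)}
\begin{enumerate}
\item Let $\kappa=1/(\alpha D)$. Player $i$ maximizes $\sum_{S\subseteq U_i}x_Sv_i(S)$ subject to $x\ge0$, $\sum_Sx_S\le1$, and $\sum_{S\ni j}x_S\le\kappa$ for all $j\in U_i$. The dual program minimizes $u+\kappa\,q(U_i)$ over $u,q\ge0$ subject to $v_i(S)\le u+q(S)$ for all $S\subseteq U_i$.
\item He reports basic optimal solutions $x_i$ and $(u_i,q_i)$, the values of the at most $m+1$ bundles in the support of $x_i$, and the values of all single items.
\item Let $\pi_j$ be the $D$th largest of the prices $q_{ij}$ with $j\in U_i$, or $0$ if there are fewer than $D$ of them. The new sets are $U_i'=\{j\in U_i:q_{ij}>\pi_j\}$. Each item lies in fewer than $D$ of them.
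\end{enumerate}

Let $\hat v_i(S)$ be the least value of $S$ under any subadditive valuation that would have sent the same messages as player $i$. Let $W$ be the maximum of $\sum x_{i,S}\hat v_i(S)$ over fractional allocations. The referee can compute $W$, and Feige's rounding gives him a candidate of expected welfare at least $W/2$. Further messages can only increase $W$.

\begin{lemma}\label{lem:prune}
Let $(O_i)$ be an allocation with $O_i\subseteq U_i$. Suppose that each item lies in $U_i$ for at most $\alpha^2D$ of the players with $O_i\ne\emptyset$. Then $\sum_iv_i(O_i)\le3\alpha W+\OPT(U')$.
\end{lemma}
\begin{proof}
Let $N'$ be the set of players with $O_i\ne\emptyset$. By dual feasibility, $v_i(O_i\setminus U_i')\le u_i+\pi(O_i)$. By subadditivity, it suffices to show that $\sum_{i\in N'}u_i\le\alpha W$ and $\pi(M)\le2\alpha W$.

The vectors $x_i/\alpha$, $i\in N'$, form a fractional allocation, because $\alpha^2D\kappa/\alpha=1$. The value of $x_i$ is at least $u_i$. This gives the first inequality.

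For the second we use complementary slackness. If $S$ is in the support of $x_i$ then $v_i(S)=u_i+q_i(S)$. So every $S'\subseteq S$ has $v_i(S')\ge v_i(S)-v_i(S\setminus S')\ge q_i(S')$, and therefore $\hat v_i(S')\ge q_i(S')$. Also, if $q_{ij}>0$ then a bundle drawn from $x_i$ contains $j$ with probability exactly $\kappa$.

Let each player independently draw a bundle from $x_i$ and bid $q_{ij}$ on each of its items. Give every item to its highest bidder. The $\hat v$-welfare is at least the sum of the winning bids, and its expectation is at most $W$. If $\pi_j>0$, the winning bid on $j$ is at least $\pi_j$ with probability at least $1-(1-\kappa)^D\ge1-e^{-1/\alpha}\ge1/(2\alpha)$.
\end{proof}

\begin{lemma}\label{lem:first}
If $\alpha^3D\ge m$, a pruning round that starts from $U_i=M$ gives $\OPT\le4\alpha W+\OPT(U')$.
\end{lemma}
\begin{proof}
Fix an optimal allocation. The players who receive at most $\alpha$ items contribute at most $\alpha W$, since each of them keeps a $1/\alpha$ fraction of his value with his best single item. There are at most $m/\alpha\le\alpha^2D$ other players. Apply Lemma~\ref{lem:prune} to their bundles.
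\end{proof}

\begin{lemma}\label{lem:finish}
If each item lies in at most $\alpha^{2s+1}$ of the sets $U_i$, then $s\ge0$ rounds suffice to obtain expected welfare $\Omega\big(\OPT(U)/((s+1)\alpha)\big)$.
\end{lemma}
\begin{proof}
Run $s$ pruning rounds, with $D=\alpha^{2s-1},\alpha^{2s-3},\dots,\alpha$. By Lemma~\ref{lem:prune}, the final sets $U_i^*$ satisfy $\OPT(U)\le3s\alpha W+\sum_iv_i(U_i^*)$. Each item lies in at most $\alpha$ of them, so we can give its remaining players distinct numbers in $[\alpha]$. Draw one number at random, and give each item to the player who holds that number for it. The $\alpha$ bundles that player $i$ might receive partition $U_i^*$. So this candidate has expected welfare at least $\sum_iv_i(U_i^*)/\alpha$.
\end{proof}

Theorem~\ref{thm:sa} follows by taking $\alpha=\lceil m^{1/(2r+2)}\rceil$, and applying Lemma~\ref{lem:first} with $D=\alpha^{2r-1}$ and Lemma~\ref{lem:finish} with $s=r-1$.

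To estimate the optimum, take instead $\alpha=\lceil m^{1/(2r+1)}\rceil$ and $D=\alpha^{2r-2},\dots,\alpha^2,1$. The final sets are then empty, so $W/2\le\OPT\le(3r+1)\alpha W$. This matches the exponent of \cite{A17}.

\subsection{A Constant Approximation for XOS Bidders}

For XOS bidders, the welfare revealed in different rounds can be added up. This replaces the factor $r$ by $1/\sqrt r$.

\begin{theorem}\label{thm:xos}
For XOS bidders and $r\le\log m$ there is an $r$-round protocol with ratio $O(m^{1/(2r+2)}/\sqrt r+\log r)$. For every fixed $\eta>0$, a constant ratio is possible in $(1+\eta)\log m/\log\log m$ rounds.
\end{theorem}

The leading constant is optimal: for $r\le(1-\eta)\log m/\log\log m$ and polynomial $\ell$, Theorem~\ref{thm:xos-lb} gives a ratio of at least $(\log m)^{\eta/2-o(1)}$. Theorem~\ref{thm:xos} will follow from the next proposition.

\begin{proposition}\label{prop:xos}
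Let $1\le r\le\log m$ and $\alpha\ge32$. Suppose that each item lies in at most $D\le m$ of the sets $U_i$, where
\begin{equation}\label{eq:cond}
D\le\alpha\,2^{-r}\,(r\alpha^2/256)^{(1-8/\alpha)r}.
\end{equation}
Then $r$ rounds suffice to obtain expected welfare $\Omega(\OPT(U)/\alpha)$ for XOS bidders.
\end{proposition}

\subsubsection*{The Algorithm}
We ignore all clause entries of player $i$ outside $U_i$. Let $T=2^rD$. Start with prices $p^1_j=0$, and with shares $z^1_{ij}=1/D$ for $j\in U_i$ and $z^1_{ij}=0$ otherwise. In round $s=1,\dots,r$:
\begin{enumerate}
\item For a list $A$ of clauses, let $c_j(\tau)$ be the number of $a\in A$ with $a_j>\tau$. Player $i$ reports a list of $T$ of his clauses, repetitions allowed, that maximizes
\[
\Psi(A)=\sum_{j\in U_i}\int_{p^s_j}^\infty\ \sum_{c=0}^{c_j(\tau)-1}\frac{\kappa_j}{\kappa_j+c}\,d\tau,\qquad\text{where }\kappa_j=rTz^s_{ij}.
\]
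For this list let $x^s_{ij}(\tau)=c_j(\tau)/(rT)$.
\item Let $\lambda^s_j=\sum_ix^s_{ij}$ and $\Lambda^s_j=\lambda^1_j+\dots+\lambda^s_j$. Set $p_j^{s+1}=\min\{\tau\ge0:\Lambda^s_j(\tau)<1\}$.
\item Let $b^s_{ij}=\int_{p^{s+1}_j}^\infty x^s_{ij}(\tau)\,d\tau$ and $\beta^s_j=\sum_ib^s_{ij}$. Set $z^{s+1}_{ij}=\frac12(z^s_{ij}+b^s_{ij}/\beta^s_j)$, with $0/0=0$.
\end{enumerate}
There are two candidates. In the first, each player bids according to a random one of his $rT$ reported clauses, and each item goes to its highest bidder. In the second, item $j$ goes to player $i$ with probability $z_{ij}^{r+1}$. This is possible because $\sum_iz^s_{ij}\le1$ throughout.

\begin{proof}[Proof of Proposition~\ref{prop:xos}]
Let $Y=\sum_j\int_0^\infty\min(\Lambda^r_j(\tau),1)\,d\tau$. In the first candidate, the top bid on $j$ exceeds $\tau$ with probability at least $1-e^{-\Lambda_j^r(\tau)}$. So that candidate has expected welfare at least $Y/2$. For $\tau\ge0$ we have $\tau\ge p_j^{s+1}$ exactly when $\Lambda_j^s(\tau)<1$. Comparing integrands for each $j$ and $\tau$ therefore gives
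\begin{equation}\label{eq:budget}
\sum_jp_j^{r+1}\le Y,\qquad\sum_{s,j}\int_{p_j^s}^\infty\min(\lambda_j^s,1)\,d\tau\le2Y,\qquad\sum_{s,j}\beta_j^s\le Y .
\end{equation}

\begin{claim}\label{clm:swap}
For every round $s$, player $i$ and clause $w$ of $v_i$,
\[
\sum_{j\in U_i:\,w_j>p_j^s}\ \int_{p_j^s}^{w_j}\frac{d\tau}{1+x_{ij}^s(\tau)/z_{ij}^s}\ \le\ r\sum_{j\in U_i}\int_{p_j^s}^\infty\min(x^s_{ij}(\tau),z^s_{ij})\,d\tau .
\]
\end{claim}
\begin{proof}
Let $A$ be the reported list. The left side equals $\Psi(A+w)-\Psi(A)$. The function $\Psi$ has diminishing returns and $A$ is optimal, so this is at most $\Psi(A)-\Psi(A-a)$ for every $a\in A$. The average of the latter over $a\in A$ is $\frac1T\sum_j\int_{p_j^s}^\infty\frac{c_j\kappa_j}{\kappa_j+c_j-1}\,d\tau$, where terms with $c_j=0$ vanish. Shares at most halve in each round, so $\kappa_j\ge1$. Hence the integrand is at most $\min(c_j,\kappa_j)$.
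\end{proof}

Fix an allocation that attains $\OPT(U)$ and a maximizing clause for each of its bundles. Let $w_j$ be the entry of item $j$ in the clause of its owner. Call $j$ \emph{good} if $w_j>4p_j^{r+1}$, and let $Q=\sum_{j\text{ good}}w_j$. By \eqref{eq:budget}, $\OPT(U)\le Q+4Y$. If $Y\ge Q/\alpha$, the first candidate suffices. So assume that $Y<Q/\alpha$.

Draw a good item $j$ with probability $w_j/Q$, and draw a uniform round $s$. Let $i$ be the owner of $j$, and put
\[
\xi=x^s_{ij}(w_j/2)/z^s_{ij},\qquad\gamma=z_{ij}^{s+1}/z_{ij}^s .
\]
Sum Claim~\ref{clm:swap} over players and rounds. On the left keep only the good items and the range $\tau\in[w_j/2,w_j]$. On the right use $\sum_i\min(x^s_{ij},z^s_{ij})\le\min(\lambda_j^s,1)$. With \eqref{eq:budget} we obtain
\[
\E\Big[\frac1{1+\xi}\Big]\le\frac{4Y}Q\le\frac4\alpha,\qquad\E\Big[\frac{\beta_j^s}{w_j}\Big]\le\frac Y{rQ}\le\frac1{r\alpha}.
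\]
So the event $\xi\ge1$ has probability at least $1-8/\alpha\ge1/2$. Since $j$ is good, $b_{ij}^s\ge\frac{w_j}4x_{ij}^s(w_j/2)$. On the event $\xi\ge1$ this gives $\gamma\ge(1+\xi)w_j/(16\beta_j^s)$. By Jensen's inequality,
\[
\E[\ln\gamma\mid\xi\ge1]\ge\ln\Big(\frac1{16}\cdot\frac\alpha8\cdot\frac{r\alpha}2\Big)=\ln\frac{r\alpha^2}{256}>0 .
\]
We always have $\gamma\ge1/2$, so $\E\ln\gamma\ge(1-8/\alpha)\ln(r\alpha^2/256)-\ln2$. By Jensen's inequality again and by \eqref{eq:cond}, the second candidate has expected welfare at least
\[
Q\cdot\E z_{ij}^{r+1}\ge Q\exp(\E\ln z^{r+1}_{ij})=\frac QD\exp(r\,\E\ln\gamma)\ge\frac Q\alpha.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:xos}]
For $r=1$ use Theorem~\ref{thm:sa}. Otherwise apply Lemma~\ref{lem:first} with an integer $\alpha\ge32$ and $D=\lceil m/\alpha^3\rceil$, and then Proposition~\ref{prop:xos} with $r-1$ rounds. The ratio is $O(\alpha)$, provided that \eqref{eq:cond} holds with $r-1$ in place of $r$.

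If $\alpha\ge\ln r$ then $(r\alpha^2)^{8/\alpha}=O(1)$. The condition then follows from $2m\le\alpha^{2r+2}(r/C)^{r-1}$, for an absolute constant $C$. This holds for some $\alpha=O(m^{1/(2r+2)}/\sqrt r+\log r)$.

For every $\alpha\ge32$, the condition also follows from $m\le(r-1)^{(1-8/\alpha)(r-1)}$. This holds for $r=\lfloor(1+\eta)\log m/\log\log m\rfloor$ and large $m$, once $\alpha$ is a constant with $(1+\eta)(1-8/\alpha)>1$.
\end{proof}

\section{A Lower Bound for Gross Substitutes Combinatorial Auctions}\label{sec:gs-lb}

\begin{theorem}\label{thm:gs-lb}
Every $r$-round protocol for matroid rank bidders with $\ell$-bit messages has ratio $\Omega\big(m^{1/(4r+1)}/(r\log(m\ell))\big)$.
\end{theorem}

For polynomial $\ell$, a constant ratio therefore needs $\Omega(\log m/\log\log m)$ rounds, and Theorem~\ref{thm:xos} matches this.

In the XOS reduction we combined the $L$ inputs of a player by taking a maximum. That operation does not preserve submodularity, so we need a replacement for it.

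\subsection{Gluing Matroids}

\begin{lemma}\label{lem:glue}
Let $E$ be a finite nonempty set. Let $k,R\ge1$, $L\ge2$ and $\lambda\ge50\ln(2|E|L)$ be integers, and let $t=6\lambda^2k$. There are a set $\Omega$ of size $2kt^2|E|$ and injections $\iota_1,\dots,\iota_L:[t]\times E\to\Omega$ with the following property. For any matroids $w_{l,h}$ on $E$ of rank at most $R$, where $l\in[L]$ and $h\in[t]$, there is a matroid $v$ on $\Omega$ of rank at most $tR$ such that
\[
\sum_hw_{l,h}(S_h)\ \le\ v(\iota_l(S))\ \le\ \sum_hw_{l,h}(S_h)+\frac{tR}k
\]
for every $l$ and every $S=\bigcup_h\{h\}\times S_h$.
\end{lemma}

\begin{proof}
The set $\Omega$ is a disjoint union of \emph{clusters} indexed by $[t]\times[kt]$, each a copy of $E\times\{0,1\}$. For each $l$ we choose $c^l\in[kt]^t$ and $\sigma^l:E\to\{0,1\}$. The map $\iota_l$ sends $(h,e)$ to the element $(e,\sigma^l(e))$ of cluster $(h,c^l_h)$. We call $l$ a \emph{user} of these $t$ clusters. Let $H_l\subseteq E\times\{0,1\}$ be the graph of $\sigma^l$. For $A\subseteq[L]$, let $u_K(A)$ be the number of users of cluster $K$ in $A$, and let $\rep(A)=\sum_K\max(u_K(A)-1,0)$. Put $\mu=\lambda R$.

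\begin{claim}\label{clm:random}
The choices can be made so that
(i) $\rep(A)\le\lambda|A|$ whenever $|A|\le4k$, and
(ii) every $T\subseteq E\times\{0,1\}$ with $|T|\ge\mu$ has $|T\setminus H_l|\ge R$ for all but at most $\lambda$ indices $l$.
\end{claim}
\begin{proof}
Choose at random. For (i), let $|A|=a\le 4k$ and expose the $at$ entries $c_h^l$, $l\in A$, one at a time. Each repeats an earlier cluster with probability at most $4/t$. So $\Pr[\rep(A)\ge\lambda a]\le\binom{at}{\lambda a}(4/t)^{\lambda a}\le4^{-\lambda a}$. Finally, $\sum_{a\ge1}L^a4^{-\lambda a}<1$.

For (ii) we may assume that $|T|=\mu$. Then $|T\setminus H_l|$ has mean $\mu/2$. By Hoeffding's inequality it is below $\mu/4$ with probability at most $e^{-\mu/8}$, independently for different $l$. Since $R\le\mu/4$, (ii) fails with probability at most $(2|E|)^\mu L^\lambda e^{-\mu\lambda/8}<1$.
\end{proof}

We first work inside one cluster $K=(h,c)$. For each user $l$ of $K$, identify $H_l$ with $E$ and extend $w_{l,h}$ to the matroid
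\[
f_l(S)=\min\{R,\ w_{l,h}(S\cap H_l)+|S\setminus H_l|\}
\]
on $K$. Let $d_l=R-f_l$ and $B=3\mu$. Call $T\subseteq K$ \emph{large} if $|T|\ge\mu$, and \emph{small} otherwise. Define
\[
\gamma(T)=\begin{cases}|T|&T\text{ small},\\ B-\sum_ld_l(T)&T\text{ large},\end{cases}
\qquad\qquad\rho(S)=\min_{T\subseteq S}\big(|S\setminus T|+\gamma(T)\big),
\]
where the sum is over the users of $K$. By (ii), $2\mu\le\gamma(T)\le3\mu$ for large $T$.

\begin{claim}\label{clm:cluster}
$\rho$ is a matroid. For every user $l$ we have $\rho(j\mid S)\ge f_l(j\mid S)$. For distinct users $l,l'$ we have $\rho(S)\le B-d_l(S)-d_{l'}(S)$.
\end{claim}
\begin{proof}
Clearly $\rho$ is integral, $\rho(\emptyset)=0$ and $\rho(j\mid S)\le1$. Let $j\notin S$, and let $T$ attain the minimum for $S+j$. If $j\notin T$ then $\rho(j\mid S)=1$. Otherwise $\rho(j\mid S)\ge\gamma(T)-\gamma(T-j)$. This difference is at least $1$ if $T-j$ is small. If $T-j$ is large, it equals $\sum_lf_l(j\mid T-j)\ge\sum_lf_l(j\mid S)$. This proves monotonicity and the inequality for marginal values.

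For submodularity, let $T,T'$ attain the minima for $S,S'$. We may assume that each of them is empty or large. It suffices to show that $\gamma(T)+\gamma(T')\ge\gamma(T\cup T')+\gamma(T\cap T')$. This is trivial if one of them is empty. If $T\cap T'$ is large, it follows from the submodularity of the $f_l$. In the remaining case the left side is at least $4\mu$ and the right side is at most $3\mu+\mu$.

For the last inequality take $T=S$. If $S$ is small, use $\mu\le B-2R$.
\end{proof}

Now we join the clusters. Following \cite{BH18}, we minimize over small sets of indices and then truncate. For $S\subseteq K$ and $A\subseteq[L]$, with $u=u_K(A)$, let
\[
\psi_K(S,A)=\begin{cases}\rho(S)&u=0,\\ f_l(S)&u=1\text{ and $l$ is the user of $K$ in $A$},\\ B-u(B-R)&u\ge2.\end{cases}
\]
This function is submodular on $K\sqcup[L]$. We check the local inequality for each type of pair.
\begin{itemize}
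\item For two elements of $K$, it holds because $\rho$ and $f_l$ are matroids.
\item For an element and a user, it holds because $\rho(j\mid S)\ge f_l(j\mid S)\ge0$.
\item For two users added to $A$, it is the last inequality of Claim~\ref{clm:cluster} when $u=0$. When $u=1$ it says that $f_l\le R$ for the user $l\in A$. When $u\ge2$ it is an equality.
\end{itemize}
Indices that are not users have no effect. Let $b=2\lambda B=tR/k$, and for $S\subseteq\Omega$ define
\[
\Phi(S,A)=b|A|+\sum_K\psi_K(S\cap K,A),\qquad v(S)=\min\Big\{tR,\ \min_{|A|\le2k}\Phi(S,A)\Big\}.
\]
Since $\psi_K\ge-B\max(u-1,0)$, property (i) gives $\Phi(S,A)\ge b|A|/2$ for $|A|\le4k$. Hence $v(\emptyset)=0$, and $\Phi(S,A)\ge tR$ when $2k<|A|\le4k$. In particular, $v(S)\le\Phi(S,A)$ for all $|A|\le4k$. The marginal values of $v$ are $0$ or $1$, because this is true of each $\Phi(\cdot,A)$.

If $v(S)=tR$ or $v(S')=tR$, the submodular inequality for $S,S'$ follows from monotonicity and $v\le tR$. Otherwise, for minimizers $A,A'$,
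\[
v(S)+v(S')\ge\Phi(S\cup S',A\cup A')+\Phi(S\cap S',A\cap A')\ge v(S\cup S')+v(S\cap S').
\]
So $v$ is a matroid.

Finally, fix $l$ and $S\subseteq[t]\times E$, and let $\omega=\sum_hw_{l,h}(S_h)\le tR$. We have $\Phi(\iota_l(S),\{l\})=\omega+b$, which is the upper bound. For the lower bound let $|A|\le2k$ and $A^+=A\cup\{l\}$. Consider a cluster $K=(h,c_h^l)$. If $u_K(A^+)=1$, its term is at least $w_{l,h}(S_h)$, because $\rho\ge f_l$. If $u_K(A^+)\ge2$, its term is at least $R-B(u_K(A^+)-1)$. Every other cluster contributes at least $-B\max(u_K(A^+)-1,0)$. Therefore
\[
\Phi(\iota_l(S),A)\ge\omega+b|A|-B\,\rep(A^+).
\]
By (i), $\rep(A^+)\le2\lambda|A|$; for $A=\emptyset$ both sides are $0$. So $\Phi(\iota_l(S),A)\ge\omega$.
\end{proof}

\subsection{The Reduction (Hidden Owner $\rightarrow$ Matroid Rank Bidders)}

\begin{proof}[Proof of Theorem~\ref{thm:gs-lb}]
Let $L=m^3\ell$, $\lambda=\lceil50\ln(2mL)\rceil$ and $k=\lfloor m^{1/(4r+1)}/(4\lambda)\rfloor$. We may assume that $k\ge\max(r,2)$, since otherwise the bound is trivial. Let $t=6\lambda^2k$, $G=2k^2t$, $P=t^r$ and $n=kG^r$.

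Let $E_0=[k]$, and let $E_s$ be a set of size $(G+2kt-1)t|E_{s-1}|$. Then
\[
|E_r|\le nP(1+1/k)^r\le nP(1+2r/k)\le3k(72\lambda^4k^4)^r\le m .
\]
At level $s$ there are $t^{r-s}$ \emph{sheets}, indexed by $[t]^{r-s}$, each a copy of $E_s$. An input will define a matroid of rank at most $t^s$ on every sheet. At level $0$ the sheets are the rows of tokens. On each sheet the matroid has rank one, and the player's token is the only element with nonzero value.

For level $s\ge1$, take $\Omega$ and $\iota_l$ from Lemma~\ref{lem:glue} with $E=E_{s-1}$ and $R=t^{s-1}$. The setup contains a random injection $\beta:[G]\times[t]\times E_{s-1}\to E_s$. The $|\Omega|-t|E_{s-1}|$ elements outside its image are called \emph{central}. For each $g$, choose $J_g$ uniformly. Let $\phi_g:\Omega\to E_s$ be a random injection that satisfies $\phi_g(\iota_{J_g}(h,e))=\beta(g,h,e)$ and sends all other elements to central elements. Whatever $J_g$ is, $\phi_g$ is a uniform injection. So this is a legal setup.

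To define the matroid of player $i$ on sheet $a$, let $w_{l,h}$ be the matroid of $Y_i^l$ on sheet $(a,h)$. Glue these by Lemma~\ref{lem:glue}, and move the result to $E_s$ by $\phi_g$. Elements outside the image of $\phi_g$ are worthless to him. A token of group $g$ that was located at element $e$ of sheet $(a,h)$ is now located at element $\beta(g,h,e)$ of sheet $a$.

On a given sheet, let $T_i$ be the locations of the tokens of $i$, and let $C$ be the set of elements that hold no token. By induction on $s$, the matroid $v_i$ on this sheet satisfies
\[
v_i(T_i)=t^s,\qquad v_i(S)\le|S\cap C|+|S\cap T_i|+s\,t^s/k .
\]
Indeed, central elements lie in $C$ and add at most $1$ each. The elements $\beta(g',\cdot,\cdot)$ of other groups are worthless to $i$. On the elements $\beta(g,\cdot,\cdot)$ of his own group, Lemma~\ref{lem:glue} applies with $l=J_g$.

At level $r$ there is a single sheet, and it is the auction. We have $\OPT\ge nP$ and $|C|\le2rnP/k$. Since $L\ge n\ell r^2k^2$, Lemma~\ref{lem:game} gives $\E\sum_i|A_i\cap T_i|\le2nP/k$. So the expected welfare is at most $5rnP/k$, and the ratio is at least $k/(5r)$.
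\end{proof}

\section{Algorithms for Submodular Combinatorial Auctions}

\begin{theorem}\label{thm:sub}
For every $r\le\log m$ there is an $r$-round protocol for submodular bidders with ratio $O(m^{1/(2r+3)}\log^2m)$.
\end{theorem}

Fix a submodular valuation $v$. For $y\in[0,1]^M$, let $V(y)=\E v(R)$, where $R$ contains each item $j$ independently with probability $y_j$. The function $V$ is monotone and concave along nonnegative directions, so $V(cy)\le cV(y)$ for $c\ge1$. We need two more standard facts:
\begin{align}
&\text{some set $K$ satisfies }\ v(K)+\textstyle\sum_jy_jv(j\mid K)\le2V(y),\label{eq:kernel}\\
&\text{if $\|y\|_1\le1$ then }\ \textstyle\sum_jy_jv(\{j\})\le2V(y).\label{eq:small}
\end{align}
For \eqref{eq:kernel}, note that $\E\sum_jy_jv(j\mid R)\le\E\sum_{j\in R}v(j\mid R-j)\le\E v(R)$. For \eqref{eq:small}, use $v(R)\ge\max_{j\in R}v(\{j\})$ and $1-e^{-a}\ge a/2$ for $a\in[0,1]$.

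A player will choose a family $\mathcal X$ of sets that includes $\emptyset$. For each $X\in\mathcal X$ he reports $X$, $v(X)$ and all the marginal values $v(j\mid X)$. A nonempty subfamily $\mathcal Y$ defines a \emph{certificate} $(u,q)$, with $u=\sum_{X\in\mathcal Y}v(X)$ and $q_j=\min_{X\in\mathcal Y}v(j\mid X)$. By submodularity, $v(S)\le u+q(S)$ for all $S$. Let $\tilde v(y)$ be the minimum of $u+q\cdot y$ over all certificates. Then $\tilde v$ is monotone and concave, and $\tilde v(\one_S)\ge v(S)$. Taking unions of subfamilies shows that $\tilde v(y+y')\le\tilde v(y)+\tilde v(y')$.

\subsection{Sketching Submodular Valuations}

\begin{lemma}\label{lem:sketch}
Let $U\subseteq M$ have at most $N$ items, where $N\le m$, and let $\frac1{2m}\le\delta\le1$. Let $\alpha\ge4$ be an integer with $\alpha^3\ge16\delta N$. There is a family of $\mathrm{poly}(m)$ sets for which $\tilde v(\delta\one_F)\le O(\alpha\log m)\,V(\delta\one_F)$ for all $F\subseteq U$.
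\end{lemma}

Taking $U=M$ and $\delta=1$ gives the following.

\begin{theorem}
Every submodular valuation has an $O(m^{1/3}\log m)$-sketch.
\end{theorem}

The idea of the proof is a dichotomy for the large sets of small value. If they often have big intersections, then one of them explains a big part of many others. If they do not, then the union of a few random ones has small value and nearly spans many of them.

\begin{proof}[Proof of Lemma~\ref{lem:sketch}]
Fix a size $1\le s\le N$ and a number $b>0$, and let $\theta=b/(\delta s)$. Call $F\subseteq U$ \emph{light} if $|F|=s$ and $F$ has a \emph{kernel}: a set $K$ with $v(K)\le b$ and $v(j\mid K)\le\theta$ for all $j\in F$. Fix one kernel for each light set. Say that $X$ \emph{serves} $F$ if, for some $\beta\in\{1,\alpha\}$, we have $v(X)\le\beta b$ and at least $\beta s/(4\alpha)$ items $j\in F$ have $v(j\mid X)\le\alpha\theta$.

\begin{claim}
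For every nonempty collection $\mathcal F$ of light sets, some $X$ serves at least a $1/(8N)$ fraction of $\mathcal F$.
\end{claim}
\begin{proof}
If $|F\cap F'|\ge s/\alpha$, then the kernel of $F'$ serves $F$ with $\beta=1$. So we may assume that two independent uniform members of $\mathcal F$ have such an intersection with probability less than $1/(8N)$.

Draw $F,F_1,\dots,F_\alpha$ independently and uniformly from $\mathcal F$, with kernels $K,K_1,\dots,K_\alpha$. Let
\[
X_l=K_1\cup\dots\cup K_l,\qquad Z_l=\{j\in U:v(j\mid X_l)>\alpha\theta\}.
\]
The sets $Z_l$ decrease with $l$. We bound the expectation of $\Sigma=\sum_{l=1}^\alpha|F\cap F_l\cap Z_{l-1}|$ from both sides.

Write $v(K\mid X)=v(K\cup X)-v(X)$. This quantity is nonincreasing along $X_0,X_1,\dots$, and it stays in $[0,b]$. Suppose that $j\in F\cap F_l\cap Z_{l-1}$. Since $v(j\mid K)\le\theta$ and $v(j\mid K_l)\le\theta$,
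\begin{align*}
v(K\mid X_{l-1})&\ge v(K+j\mid X_{l-1})-\theta=v(j\mid X_{l-1})+v(K\mid X_{l-1}+j)-\theta,\\
v(K\mid X_l)&\le v(j\mid X_l)+v(K\mid X_l+j)\le\theta+v(K\mid X_{l-1}+j).
\end{align*}
So $v(K\mid X_l)$ drops by more than $(\alpha-2)\theta\ge\alpha\theta/2$ at step $l$. Hence $\Sigma$ has at most $2b/(\alpha\theta)=2\delta s/\alpha$ nonzero terms. Each term is at most $s$, and it is below $s/\alpha$ unless $|F\cap F_l|\ge s/\alpha$. Therefore
\[
\E\Sigma\le\frac{2\delta s^2}{\alpha^2}+\frac{\alpha s}{8N}.
\]

In the other direction, let $p_j=\Pr[j\in F]$ and $z=\E|F\cap Z_\alpha|$. The sets $F$, $F_l$ and $Z_{l-1}$ are independent. By Cauchy--Schwarz,
\[
\E|F\cap F_l\cap Z_{l-1}|=\E\sum_{j\in Z_{l-1}}p_j^2\ge\frac1N\Big(\E\sum_{j\in Z_{l-1}}p_j\Big)^2\ge\frac{z^2}N .
\]
Together the two bounds give $z^2\le2\delta Ns^2/\alpha^3+s/8\le s^2/4$. So for some outcome of $X_\alpha$, the mean of $|F\cap Z_\alpha|$ over $\mathcal F$ is at most $s/2$. By Markov's inequality, at least a third of $\mathcal F$ has $|F\cap Z_\alpha|\le3s/4$. Since $v(X_\alpha)\le\alpha b$, the set $X_\alpha$ serves these members with $\beta=\alpha$.
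\end{proof}

There are at most $2^N$ light sets, so repeating the claim serves all of them with $O(N^2)$ sets. Let $\mathcal X$ consist of $\emptyset$ and these sets, for every $s$ and every power of two $b\in[\delta,4v(M)]$.

Now fix $F\subseteq U$. If $V(\delta\one_F)=0$, the certificate of $\emptyset$ suffices. Otherwise $V(\delta\one_F)\ge\delta$, because values are integers. Choose a power of two $b$ between $2V(\delta\one_F)$ and $4V(\delta\one_F)$. By \eqref{eq:kernel}, some $K$ has $v(K)+\delta\sum_{j\in F}v(j\mid K)\le b$.

We remove the items of $F$ in batches. Let $F'$ be the remaining items, and let $s=\lceil|F'|/2\rceil$. The $s$ items of $F'$ with the smallest $v(j\mid K)$ all have $v(j\mid K)\le b/(\delta s)$, so they form a light set. Some $X\in\mathcal X$ serves it. This gives a batch $Q\subseteq F'$ with $|Q|\ge\beta s/(4\alpha)$ and
\[
\tilde v(\delta\one_Q)\le v(X)+\delta|Q|\alpha\theta\le\frac{5\alpha b|Q|}s\le10\alpha b\,\frac{|Q|}{|F'|}.
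\]
Remove $Q$ and repeat. Summing over the batches gives $\tilde v(\delta\one_F)\le10\alpha b(1+\ln m)$.
\end{proof}

\subsection{An $\tilde O(m^{1/(2r+3)})$-Approximation in $r$ Rounds}

Let $\alpha=\max\{4,\lceil(16m)^{1/(2r+3)}\rceil\}$, $D=\alpha^{2r-1}$ and $N=\lfloor m/\alpha\rfloor$. Then $\alpha^3\ge16\delta N$ for every $\delta\le1/D$. Let $\mathcal P$ be the set of matrices $(y_{ij})$ with $0\le y_{ij}\le1/D$ and $\sum_iy_{ij}\le1$. For a vector $y$, let $\bar y=(\|y\|_1/m)\one_M$.

\subsubsection*{The Algorithm}
\begin{enumerate}
\item For every $t\in[m]$, each player finds a set $K_t$ that satisfies \eqref{eq:kernel} for the vector $(t/m)\one_M$. Let $M_t$ be the $N$ items with the largest $v(j\mid K_t)$. His family consists of $\emptyset$, the sets $K_t$, and the families of Lemma~\ref{lem:sketch} for every $U=M_t$ and every power of two $\delta\in[\frac1{2m},\frac1D]$. He reports this family in the first round.
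\item Let $(y_i)\in\mathcal P$ maximize $\sum_i\tilde v_i(y_i)$, and let $\Gamma$ be the maximum. One candidate gives each item $j$ independently to player $i$ with probability $y_{ij}$. Another candidate does the same with the vectors $\bar y_i$. This is possible because $\sum_i\|y_i\|_1\le m$.
\item By the minimax theorem, there are convex combinations $(u_i,q_i)$ of the certificates of each player such that $\sum_i(u_i+q_i\cdot y_i')\le\Gamma$ for all $(y_i')\in\mathcal P$. Let $\pi_j$ be the $D$th largest of the $q_{ij}$, or $0$ if $n<D$. Let $U_i=\{j:q_{ij}>\pi_j\}$.
\item Each item lies in fewer than $D$ of the sets $U_i$. Apply Lemma~\ref{lem:finish} in the remaining $r-1\ge0$ rounds.
\end{enumerate}

\begin{lemma}\label{lem:spread}
For every player and every $y\in[0,1/D]^M$, $\ \tilde v(y)\le O(\alpha\log^2m)\,V(y)+4\alpha V(\bar y)$.
\end{lemma}
\begin{proof}
If $\|y\|_1\le1$, use \eqref{eq:small} and the certificate of $\emptyset$. Otherwise let $t=\lceil\|y\|_1\rceil\le2\|y\|_1$. We split $y$ into parts and add their bounds.

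Every $j\notin M_t$ has $v(j\mid K_t)\le\frac\alpha m\sum_{j'}v(j'\mid K_t)$. So the part of $y$ outside $M_t$ contributes at most
\[
v(K_t)+\frac{\alpha t}m\sum_{j'}v(j'\mid K_t)\le2\alpha V\Big(\frac tm\one_M\Big)\le4\alpha V(\bar y).
\]
The entries in $M_t$ that are at most $1/m$ contribute at most $2V(y)$, by \eqref{eq:small}. The other entries fall into $O(\log m)$ classes $F=\{j\in M_t:y_j>1/m,\ \delta\le y_j<2\delta\}$, where $\delta$ is a power of two. By Lemma~\ref{lem:sketch}, each class contributes at most $2\tilde v(\delta\one_F)\le O(\alpha\log m)V(y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
The two candidates of step 2 have expected welfare $\sum_iV_i(y_i)$ and $\sum_iV_i(\bar y_i)$. By Lemma~\ref{lem:spread}, one of them has expected welfare $\Omega(\Gamma/(\alpha\log^2m))$.

In step 3, give each item in equal shares $1/D$ to the at most $D$ players with the largest $q_{ij}$. This point of $\mathcal P$ shows that $\sum_iu_i+\pi(M)\le\Gamma$. For an optimal allocation $(O_i)$ we have $v_i(O_i\setminus U_i)\le u_i+\pi(O_i)$. Hence $\OPT\le\Gamma+\OPT(U)$. Step 4 obtains expected welfare $\Omega(\OPT(U)/(r\alpha))$, so the ratio is $O(\alpha(\log^2m+r))$.
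\end{proof}

\end{document}
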